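\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fz}{\mathfrak{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\bs}{\backslash}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Per}{\operatorname{Per}}
\renewcommand{\Re}{\operatorname{Re}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}{Problem}[section]
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

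\begin{document}

\title{On global intertwining periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be a symmetric subgroup of a connected reductive group over a number field. We prove that the global intertwining periods attached to cuspidal data converge absolutely in a cone, continue meromorphically and satisfy functional equations. We compute the regularized $H$-period of every cuspidal Eisenstein series, and we prove the Maass--Selberg relations for its truncated period. For Galois involutions these results are due to Jacquet, Lapid and Rogawski. Here the involution is arbitrary, no condition is imposed on modulus characters, and the period may be twisted by any automorphic character. As applications we obtain a distinction criterion for cuspidal data and a general criterion for poles of Eisenstein series in terms of periods.
\end{abstract}

\maketitle

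\section{Introduction}

Let $F$ be a number field with ring of adeles $\A$, let $G$ be a connected reductive group over $F$, and let $\theta$ be an $F$-involution of $G$. Put $H=(G^\theta)^\circ$ and fix a character $\chi$ of $H(F)\bs H(\A)$, not necessarily unitary. We make no further assumption on $(G,\theta,\chi)$. This paper is about the integrals of Eisenstein series against $\chi^{-1}$ over $H(F)\bs H(\A)$. These integrals usually diverge. Unfolding them formally leads to the global counterparts of the local intertwining periods of Matringe, Offen and Yang \cite{MOY}.

Let $P=M\ltimes U$ be a parabolic subgroup, let $\varphi$ be a section induced from a cuspidal representation $\sigma$ of $M(\A)$, and let $E(\varphi,\lambda)$ be the associated Eisenstein series. For $\eta\in G(F)$, conjugation by $\eta$ turns $(\theta,H,\chi)$ into a triple $(\theta_\eta,H_\eta,\chi_\eta)$. We call $\eta$ \emph{admissible} if $\theta_\eta(M)=M$. In that case $\theta_\eta$ induces an involution $\vartheta$ of $\fa_M$, and the global intertwining period of $\eta$ is the integral
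\[
J_P(\eta,\varphi,\lambda)=\int_{A_M^+M_\eta(F)U_\eta(\A)\bs H_\eta(\A)}\varphi_\lambda(h\eta)\,\chi_\eta(h)^{-1}\,dh .
\]
Here $M_\eta=M\cap H_\eta$, $U_\eta=U\cap H_\eta$, and $A_M^+$ is the $\vartheta$-fixed part of the split component of $M$. The integral makes formal sense for $\lambda$ in a translate $\nu+(\fa_{M,\C}^*)^-$ of the $(-1)$-eigenspace of $\vartheta$, where $\nu$ records $\chi$ and the modulus characters. We call $\xi=(\vartheta,\nu)$ the \emph{type} of $\eta$. There are finitely many types, but there may be infinitely many double cosets $P(F)\eta H(F)$ of a given type. We write $J_P(\xi,\varphi,\lambda)$ for the sum of their intertwining periods.

\begin{prob}\label{prob}
Show that $J_P(\xi,\varphi,\lambda)$ converges in a cone and continues meromorphically, find its functional equations, and express the periods of Eisenstein series in terms of it.
\end{prob}

When $\theta$ is a Galois involution, Problem \ref{prob} was solved by Jacquet, Lapid and Rogawski \cite{JLR} for $\mathrm{GL}_n$ and by Lapid and Rogawski \cite{LR} in general. Other families have been studied one at a time, and often for special parabolic subgroups. See \cite{JR,Off06} for symplectic periods, \cite{LO} for $\mathrm{Sp}_n\times\mathrm{Sp}_n\subset\mathrm{Sp}_{2n}$, \cite{SX,MOY2} for inner forms of $\mathrm{GL}_n$, and \cite{PWZ} for several further pairs. Zydor \cite{Zyd} defined truncated and regularized periods for every reductive subgroup. Chaudouard and Chen \cite{CC} recently deduced from local considerations that many regularized periods of Eisenstein series vanish. The local analogue of Problem \ref{prob} is treated in \cite{MOY} under an assumption on modulus characters, and in \cite{CM} without that assumption over non-archimedean fields. To our knowledge the global problem has remained open for a general involution.

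We solve Problem \ref{prob} for all $(G,\theta,\chi)$. Convergence is Theorem \ref{thm:conv}. In Theorem \ref{thm:main} we prove the meromorphic continuation and the functional equation
\[
J_{P'}(\xi,M_{P'|P}(\lambda)\varphi,\lambda)=J_P(\xi,\varphi,\lambda),
\]
which holds whenever $P$ and $P'$ have Levi subgroup $M$ and contain the same $\vartheta$-fixed roots. In Theorem \ref{thm:reg} we compute the regularized period of $E(\varphi,\lambda)$. It vanishes identically unless some $\theta_\eta$ acts by $-1$ on $\fa_M^G$, and in that case it is the intertwining period of the open orbit. The vanishing half of this statement is closely related to \cite{CC}. Theorem \ref{thm:MS} gives the Maass--Selberg relations, that is, a finite formula for the truncated period of $E(\varphi,\lambda)$.

We give two applications. Corollary \ref{cor:dist} is a global counterpart of the criterion of \cite{MOY} for the distinction of representations induced from cuspidal ones. Corollary \ref{cor:pole} shows that non-vanishing periods on a maximal Levi subgroup force poles of Eisenstein series. This is the principle behind the residue method of \cite{JR,PWZ}, and we prove it for all symmetric pairs with no convergence hypothesis.

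The proofs in \cite{JLR,LR} rest on an inductive study of truncated Eisenstein series. We argue differently, and truncation appears only at the end. For convergence, we pair a majorant of $\varphi$ with a theta series of $H\bs G$. This series has moderate growth, and the part of its constant term coming from a given type is supported in a cone. All double cosets of that type are thus handled at once.

For the continuation, we regularize the period by an element of the Bernstein center of $H(F_v)$ at one finite place $v$. The use of such an element to remove a divergence goes back to the regularized theta integrals of Kudla and Rallis \cite{KR} and of Ichino \cite{Ich}. If $\varphi$ is supported on the open orbit at $v$, the period converges and unfolds to the open intertwining period. A local uniqueness argument extends this identity to all $\varphi$. The other types are reached by crossing walls, as in \cite{LR,MOY}.

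Two limitations should be noted. The inducing data are cuspidal throughout, so truncated periods of residual Eisenstein series are obtained only by taking residues in Theorem \ref{thm:MS}. Also, as in \cite{LR}, we continue the sum over a type and not its individual terms.

Section \ref{sec:notation} fixes notation and recalls the facts we need about Eisenstein series. In Section \ref{sec:periods} we define the intertwining periods and prove their convergence. Section \ref{sec:reg} constructs the regularized period. The main theorems and their applications are in Section \ref{sec:main}.

\section{Notation and preliminaries}\label{sec:notation}

Algebraic groups are defined over $F$ unless we say otherwise, and Lie algebras are denoted by gothic letters. We write $[R]=R(F)\bs R(\A)$. Discrete groups carry the counting measure, and $[R]$ has volume one when $R$ is unipotent. If $B$ is a closed subgroup of a unimodular group $B'$, then $\int_{B\bs B'}$ is the invariant functional on functions satisfying $f(bh)=\delta_B(b)f(h)$. We fix a Haar measure on $H(\A)$.

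\subsection{Parabolic subgroups}

Fix a maximal split torus $S$ of $H$ and a maximal split torus $T_0\supset S$ of $G$. Let $M_0$ be the centralizer of $T_0$ and $W$ its Weyl group. Fix a maximal compact subgroup $K$ of $G(\A)$ in good position with respect to $M_0$. Unless stated otherwise, parabolic and Levi subgroups contain $M_0$, and $P=M\ltimes U$ and $Q=L\ltimes V$ are Levi decompositions. Let $\CP(M)$ be the set of parabolic subgroups with Levi subgroup $M$.

Let $T_M$ be the split part of the center of $M$, let $\fa_M=X_*(T_M)\otimes\R$, and put $\fa_0=\fa_{M_0}$. For $M\subset L$ we have $\fa_M=\fa_L\oplus\fa_M^L$. We give $\fa_0$ the orthogonal sum of the Killing form on $\fa_0^G$ and a rational $\theta$-invariant inner product on $\fa_G$. Subspaces carry the Euclidean measure. Let $H_M:M(\A)\to\fa_M$ be the Harish-Chandra map, with kernel $M(\A)^1$, and let $H_P$ be its extension to $G(\A)=U(\A)M(\A)K$. We have $M(\A)=A_M\times M(\A)^1$, where $A_M\cong\fa_M$ is the usual subgroup of $T_M(F\otimes\R)$. We write $m=e^{H_M(m)}m^1$ accordingly.

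Let $R(P)$ be the set of roots of $T_M$ in $U$, with root spaces $\fg_\alpha$, and let $\delta_P=e^{\langle2\rho_P,H_P\rangle}$. Let $\alpha^\vee\in\fa_M$ be the vector dual to $\alpha$. For $P,P'\in\CP(M)$ and $g\in G(\A)$ we have, uniformly in $g$,
\begin{equation}\label{eq:orth}
H_{P'}(g)-H_P(g)\in\sum_{\alpha\in R(P)\smallsetminus R(P')}\R_{\ge0}\,\alpha^\vee+O(1).
\end{equation}
This is the positivity of the orthogonal set $\{-H_P(g)\}$, summed along a minimal gallery; see \cite[\S\S17--18]{Art}.

Fix a right $K$-invariant height $\|\cdot\|$ on $G(\A)$ as in \cite[I.2.2]{MW}. For a subgroup $R$ put $\|g\|_R=\inf_{\gamma\in R(F)}\|\gamma g\|$. A smooth function $\psi$ on $[G]$ has \emph{uniform moderate growth} if it is right invariant under a compact open subgroup of $G(\A_f)$ and all its derivatives are $O(\|g\|^{N_0})$ for a single $N_0$. For a fixed level and a fixed $N_0$ these functions form a Fr\'echet space. We write $\psi_Q$ for the constant term along $Q$.

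\subsection{The symmetric subgroup}\label{sec:symm}

For $\eta\in G$ put $\theta_\eta=\Ad(\eta)\,\theta\,\Ad(\eta)^{-1}=\Ad(x_\eta)\,\theta$, where $x_\eta=\eta\,\theta(\eta)^{-1}$. Put $H_\eta=\eta H\eta^{-1}$, and $R_\eta=R\cap H_\eta$ for a subgroup $R$. We transport $\chi$ and the Haar measure to $H_\eta(\A)$, and we call the resulting character $\chi_\eta$. By the Jacobson--Morozov theorem, each unipotent element of $H(F_v)$ lies in a homomorphic image of the perfect group $\mathrm{SL}_2(F_v)$. Hence $\chi$ is trivial on the adelic points of unipotent subgroups. We put
\[
[H]^G=A_G^\theta H(F)\bs H(\A).
\]

Fix a minimal parabolic subgroup of $H$ containing $S$. Let $N_H$ be its unipotent radical and $\fc_H\subset\fa_S=X_*(S)\otimes\R$ its closed positive chamber. For $Y\in\fa_0$, let $Q(Y)$ be the parabolic subgroup of $G$ whose roots are those non-negative on $Y$. Consider the finite set
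\[
\CQ=\{Q(Y)\mid Y\in\fc_H\}.
\]
If $Q=L\ltimes V\in\CQ$, then $Q$ and $L$ are $\theta$-stable. Moreover $Q_H=Q\cap H$ is a parabolic subgroup of $H$, with Levi subgroup $L_H=(L^\theta)^\circ$ and unipotent radical $V_H=V^\theta$. Any $\theta$-stable parabolic subgroup of $G$, whether or not it contains $M_0$, has a $\theta$-stable Levi subgroup and is therefore defined by a cocharacter of $H$. So it is $H(F)$-conjugate to a member of $\CQ$. This member is unique, because conjugate standard parabolic subgroups of $H$ are equal and self-normalizing.

Reduction theory gives $H(\A)=H(F)\,\omega\exp(\fc_H)\,C$, with $\omega\subset N_H(\A)$ and $C\subset H(\A)$ compact. The roots of $S$ in $\fg$ cut $\fc_H$ into finitely many closed cones $\fc$ with non-empty interior. For $Y$ in the interior of $\fc$, choose a minimal parabolic subgroup $P_\fc\subset Q(Y)$. Its unipotent radical contains $N_H$, and its closed positive chamber contains $\fc$. Thus $\omega\exp(\fc)$ lies in a Siegel set of $G$ for $P_\fc$. In particular, for some $N$,
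\begin{equation}\label{eq:norms}
\|h\|_H\ll\|h\|_G^N,\qquad h\in H(\A).
\end{equation}

\begin{lem}\label{lem:decay}
Let $\psi$ have uniform moderate growth on $[G]$, and suppose that $A_G^\theta$ acts on $\psi$ by $\chi$. If $\psi_Q$ vanishes on $H(\A)$ for every $Q\neq G$ in $\CQ$, then $\int_{[H]^G}|\psi\chi^{-1}|$ is finite and is bounded by a continuous seminorm of $\psi$.
\end{lem}

\begin{proof}
Let $h=ne^Yk$ with $n\in\omega$, $Y\in\fc\cap\fa_0^G$ and $k\in C$. The cone $\fc\cap\fa_0^G$ is pointed, so it is spanned by finitely many non-zero vectors $Y_j$. If $Y=\sum t_jY_j$ with $t_j\ge0$, then $t_j\gg\|Y\|$ for some $j$. The group $Q=Q(Y_j)$ is a proper member of $\CQ$ containing $P_\fc$, and every root $\alpha$ in its unipotent radical satisfies $\langle\alpha,Y\rangle\gg\|Y\|$. Approximation by the constant term \cite[I.2.10--I.2.12]{MW} gives, for every $N$,
\[
|\psi(h)|=|\psi(h)-\psi_Q(h)|\ll_N e^{-N\|Y\|}.
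\]
The implied constant is a continuous seminorm of $\psi$. Since $\chi^{-1}$ and the density of the measure grow at most exponentially in $Y$, the lemma follows.
\end{proof}

\subsection{Eisenstein series}

Let $\sigma$ be an irreducible cuspidal automorphic representation of $M(\A)$ that is trivial on $A_M$. For $P\in\CP(M)$, let $\CA_P(\sigma)$ be the space of smooth functions $\varphi$ on $U(\A)M(F)\bs G(\A)$ such that $m\mapsto\delta_P(m)^{-1/2}\varphi(mg)$ is a smooth $\sigma$-isotypic cusp form for every $g$. We do not require $K_\infty$-finiteness, and at each level $\CA_P(\sigma)$ is a Fr\'echet space. For $\lambda\in\fa_{M,\C}^*$ put $\varphi_\lambda=e^{\langle\lambda,H_P\rangle}\varphi$, and define $I(g,\lambda)$ by $(I(g,\lambda)\varphi)_\lambda=\varphi_\lambda(\,\cdot\,g)$. For $P'=M\ltimes U'$ put
\[
E(g,\varphi,\lambda)=\sum_{\gamma\in P(F)\bs G(F)}\varphi_\lambda(\gamma g),\qquad
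(M_{P'|P}(\lambda)\varphi)_\lambda(g)=\int_{(U\cap U')(\A)\bs U'(\A)}\varphi_\lambda(ug)\,du .
\]
These converge absolutely when $\langle\Re\lambda,\alpha^\vee\rangle$ is large for all $\alpha\in R(P)$, respectively for all $\alpha\in R(P)\smallsetminus R(P')$.

We call a family of linear maps on $\CA_P(\sigma)$ \emph{meromorphic} if the following holds at each level and locally in $\lambda$: after multiplication by a non-zero holomorphic function, it is a holomorphic and locally equicontinuous family. We use the following standard facts. See \cite[I.2.18, II.1.7, IV.1]{MW}, and \cite{Lap,BL} for smooth sections.

\begin{enumerate}
\item[(E1)] For every $N$ we have $|\varphi(umk)|\ll\delta_P(m)^{1/2}\|m^1\|_M^{-N}$. The implied constant is a continuous seminorm of $\varphi$.
\item[(E2)] The maps $E(\cdot,\lambda)$ and $M_{P'|P}(\lambda)$ continue meromorphically. Locally in $\lambda$, the first takes values in a fixed Fr\'echet space of functions of uniform moderate growth. Singularities lie on hyperplanes $\langle\lambda,\alpha^\vee\rangle=\text{const}$, with $\alpha\in R(P)\smallsetminus R(P')$ in the case of $M_{P'|P}$.
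\item[(E3)] We have $E(M_{P'|P}(\lambda)\varphi,\lambda)=E(\varphi,\lambda)$ and $M_{P''|P'}(\lambda)M_{P'|P}(\lambda)=M_{P''|P}(\lambda)$.
\item[(E4)] For $Q=L\ltimes V$ we have $E(\varphi,\lambda)_Q=\sum_wE_{Q,w}$. Here $w$ runs over the elements of $W$ with $wMw^{-1}\subset L$, modulo the Weyl group of $L$ on the left. The term $E_{Q,w}$ is the partial Eisenstein series of $M(w,\lambda)\varphi$, formed from a parabolic subgroup $P_w\subset Q$ with Levi subgroup $wMw^{-1}$. For each $g$, the function $l\mapsto E_{Q,w}(lg)$ is an Eisenstein series on $L$ induced from $(P_w\cap L,w\sigma)$, with parameter $w\lambda+\rho_Q$.
\end{enumerate}
The parameters for which $A_G^\theta$ acts on $E(\varphi,\lambda)$ by $\chi$ form the affine space
\[
\CV=\{\lambda\in\fa_{M,\C}^*\mid e^{\langle\lambda,H_M(a)\rangle}=\chi(a)\text{ for all }a\in A_G^\theta\}.
\]
It is stable under translation by $(\fa_M^G)^*_\C$.

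\section{Intertwining periods}\label{sec:periods}

\subsection{Parabolic orbits}

The following lemma is well known; compare \cite{LR,Off17}.

\begin{lem}\label{lem:orbits}
Let $k$ be $F$ or a completion of $F$.
\begin{enumerate}
\item Each double coset in $P(k)\bs G(k)/H(k)$ contains an element $\eta$ such that $\theta_\eta$ stabilizes a maximal $k$-split torus of $M$. For such $\eta$, the group $M\cap\theta_\eta(P)$ is parabolic in $M$, with Levi subgroup $M'=M\cap\theta_\eta(M)$ and unipotent radical $N=M\cap\theta_\eta(U)$. The group $P_\eta$ has a normal unipotent subgroup whose image in $M$ is $N$. If $N=1$, then $\theta_\eta(M)=M$.
\item If $\eta\in G(F)$ is admissible, that is, if $\theta_\eta(M)=M$, then $P_\eta=M_\eta\ltimes U_\eta$. The admissible elements of $P(F)\eta H(F)$ are those of $M(F)\eta H(F)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By \cite[Lemma 2.4]{HW}, the group $P$ contains a $\theta_\eta$-stable maximal $k$-split torus. We may conjugate it into $M$ by an element of $P(k)$. The description of $M\cap\theta_\eta(P)$ then follows from the root space decomposition. The unipotent radical of $P\cap\theta_\eta(P)$ has Lie algebra $\mathfrak n\oplus(\mathfrak u\cap\theta_\eta\mathfrak m)\oplus(\mathfrak u\cap\theta_\eta\mathfrak u)$. Its group of $\theta_\eta$-fixed points is connected and normal in $P_\eta$. It maps onto $N$, because for $Z\in\mathfrak n$ the vector $Z+\theta_\eta Z$ is fixed and $\theta_\eta Z\in\mathfrak u$. If $N=1$, then $M=M'\subset\theta_\eta(M)$.

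(2) We have $P\cap\theta_\eta(P)=M\ltimes(U\cap\theta_\eta U)$, and both factors are $\theta_\eta$-stable. This gives the first claim. Suppose that $p\eta$ is admissible, with $p\in P(F)$. Then $p^{-1}Mp$ is a $\theta_\eta$-stable Levi subgroup of $P\cap\theta_\eta(P)$. So it equals $uMu^{-1}$ for a unique $u\in(U\cap\theta_\eta U)(F)$. By uniqueness $u\in U_\eta(F)$. Since $pu\in M(F)$, we get $p\eta\in M(F)\eta H(F)$.
\end{proof}

Let $\eta$ be admissible and let $\vartheta$ be the involution of $\fa_M$ induced by $\theta_\eta$. We mark its eigenspaces by the superscripts $\pm$, and we put $A_M^+=\exp\fa_M^+$. A root $\alpha$ of $T_M$ is \emph{imaginary} if $\vartheta\alpha=\alpha$, \emph{real} if $\vartheta\alpha=-\alpha$, and \emph{complex} otherwise. Define $\nu\in(\fa_{M,\C}^*)^+$ by
\[
e^{\langle\nu,H_M(a)\rangle}=\chi_\eta(a)\,\delta_{P_\eta}(a)\,\delta_P(a)^{-1/2},\qquad a\in A_M^+ .
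\]
The pair $\xi=(\vartheta,\nu)$ is the \emph{type} of $\eta$ for $P$. Let $\CS_P(\xi)$ be the set of admissible classes of type $\xi$ in $M(F)\bs G(F)/H(F)$. By Lemma \ref{lem:orbits} it injects into $P(F)\bs G(F)/H(F)$. Put
\[
R_\vartheta(P)=\{\alpha\in R(P)\mid\vartheta\alpha\notin R(P)\}.
\]

The set $R_\vartheta(P)$ is stable under $-\vartheta$, so its contribution to $\rho_P$ vanishes on $\fa_M^+$. A pair of complex roots $\{\alpha,\vartheta\alpha\}\subset R(P)$ contributes equally to $\delta_{P_\eta}$ and to $\delta_P^{1/2}$ on $A_M^+$. Therefore
\begin{equation}\label{eq:nu}
\nu=d\chi_\eta|_{\fa_M^+}+\sum_{\alpha\in R(P)\text{ imaginary}}\Bigl(\dim\fg_\alpha^{\theta_\eta}-\tfrac12\dim\fg_\alpha\Bigr)\alpha .
\end{equation}
In particular $\CS_P(\xi)$ depends on $P\in\CP(M)$ only through its imaginary roots.

There are finitely many types. Indeed, $\vartheta$ permutes the roots and agrees with $\theta$ on $\fa_G$, so it has finitely many possible values. Next, after multiplying $\eta$ on the right by an element of $H(F)$, the map $\Ad(\eta^{-1})$ sends $\fa_M^+$ into $\fa_S$. It then agrees on $\fa_M^+$ with an element of $W$. So \eqref{eq:nu} takes finitely many values.

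Let $T_M^G=(T_M\cap G_{\mathrm{der}})^\circ$. We say that $P$ is \emph{of split type} if $\theta_\eta$ inverts $T_M^G$ for some $\eta\in G(\bar F)$. In that case we put
\[
\Omega_P=\{g\in G\mid\theta_g(P)\text{ is opposite to }P\}.
\]
Otherwise we put $\Omega_P=\emptyset$. The set $\Omega_P$ is Zariski open, left $P$-invariant and right $H$-invariant.

\begin{lem}\label{lem:open}
For every field $k\supset F$, we have $\Omega_P(k)=P(k)\cdot\{\eta\in G(k)\mid\theta_\eta\text{ inverts }T_M^G\}$.
\end{lem}

\begin{proof}
If $\theta_\eta$ inverts $T_M^G$, it stabilizes $M$ and takes $P$ to the opposite group $\bar P$. This gives one inclusion. Conversely, let $\theta_{\eta_0}$ invert $T_M^G$ and let $g\in\Omega_P(k)$. Then $P\cap\theta_g(P)$ is a Levi subgroup of $P$. After translating $g$ by $U(k)$ we may assume that it is $M$. Both $\theta_g$ and $\theta_{\eta_0}$ now take $(P,M)$ to $(\bar P,M)$. So they differ by conjugation by an element of $M$, and they agree on $T_M$.
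\end{proof}

If $\eta\in G(F)$ and $\theta_\eta$ inverts $T_M^G$, then $U_\eta=1$ and $A_M^+=A_G^\theta$. All such $\eta$ have the same type, which we denote by $\xi_P$.

\subsection{Convergence}

Let $\xi=(\vartheta,\nu)$ be a type, and put $\CV_\xi=\nu+(\fa_{M,\C}^*)^-$. For $\eta\in\CS_P(\xi)$ let $B_\eta=A_M^+M_\eta(F)U_\eta(\A)$. For $\lambda\in\CV_\xi$ define
\[
J_P(\eta,\varphi,\lambda)=\int_{B_\eta\bs H_\eta(\A)}\varphi_\lambda(h\eta)\chi_\eta(h)^{-1}\,dh,\qquad
J_P(\xi,\varphi,\lambda)=\sum_{\eta\in\CS_P(\xi)}J_P(\eta,\varphi,\lambda).
\]
By the definition of $\nu$, the integrand transforms under $B_\eta$ by its modulus character. If $P$ is of split type, then $\CV_{\xi_P}=\CV$, and we call $J_P^{\mathrm{op}}(\varphi,\lambda)=J_P(\xi_P,\varphi,\lambda)$ the \emph{open intertwining period}. Otherwise we set $J_P^{\mathrm{op}}=0$. For $c>0$ put
\[
\CD_P(\xi,c)=\{\lambda\in\CV_\xi\mid\langle\Re(\lambda-\nu),\alpha^\vee\rangle>c\text{ for all }\alpha\in R_\vartheta(P)\}.
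\]
This convex open set is not empty. It contains $\nu+t(\lambda_0-\vartheta\lambda_0)$ for $\lambda_0$ strictly $P$-dominant and $t$ large.

\begin{thm}\label{thm:conv}
There is $c>0$ such that the sum and the integrals defining $J_P(\xi,\varphi,\lambda)$ converge absolutely for $\lambda\in\CD_P(\xi,c)$. For $\Re\lambda$ in a compact set, the sum of the integrals of the absolute values is bounded by a continuous seminorm of $\varphi$. Thus $J_P(\xi,\cdot,\lambda)$ is a holomorphic family of $(H(\A),\chi)$-equivariant linear forms on $I(\cdot,\lambda)$.
\end{thm}

\begin{proof}
We may replace $\chi$ by $|\chi|$ and $\lambda$ by $\Re\lambda$. By (E1) we may replace $|\varphi_\lambda|$ by
\[
\Psi(umk)=e^{\langle\lambda+\rho_P,H_M(m)\rangle}\|m^1\|_M^{-N},
\]
with $N$ as large as we like. Fix a non-zero, non-negative $f_0\in C_c(G(\A))$. Right translation by a compact set changes $\Psi$ by a bounded factor. Hence $\Psi(g)\ll\int\Psi(gy)f_0(y)\,dy$.

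\emph{Step 1: a theta series.} Put
\[
\Phi(g)=\int_{H(\A)}f_0(h^{-1}g)\chi(h)^{-1}dh,\qquad
\Theta(g)=\sum_{\gamma\in H(F)\bs G(F)}\Phi(\gamma g).
\]
Then $\Theta(g)=\int_{[H]}\sum_{\gamma\in G(F)}f_0(h^{-1}\gamma g)\chi(h)^{-1}dh$. The inner sum is bounded by a power of $\|g\|$, uniformly in $h$ (see \cite[I.2.4]{MW}). It vanishes unless $\|h\|_G\ll\|g\|$. By \eqref{eq:norms}, the integral is then over a region on which $\|h\|_H$ is bounded by a power of $\|g\|$. Hence $\Theta(g)\ll\|g\|^{N_0}$ for some $N_0$.

\emph{Step 2: unfolding.} All the functions involved are non-negative, so
\begin{align*}
\sum_{\eta\in\CS_P(\xi)}\int_{B_\eta\bs H_\eta(\A)}\Psi(h\eta)\chi_\eta(h)^{-1}dh
&\ll\sum_{\eta\in\CS_P(\xi)}\int_{B_\eta\bs G(\A)}\Psi(g)\Phi(\eta^{-1}g)\,dg\\
&=\int_{A_M^+M(F)U(\A)\bs G(\A)}\Psi(g)\Theta_\xi(g)\,dg,
\end{align*}
where
\[
\Theta_\xi(g)=\int_{[U]}\sum_{\eta\in\CS_P(\xi)}\ \sum_{\gamma\in P_\eta(F)\bs P(F)}\Phi(\eta^{-1}\gamma ug)\,du .
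\]
The cosets $H(F)\eta^{-1}\gamma$ that occur are distinct, so $\Theta_\xi(g)\le\int_{[U]}\Theta(ug)\,du$. By Step 1 there is $N_1$, independent of $N$ and $\lambda$, such that
\begin{equation}\label{eq:growth}
\Theta_\xi(e^Ymk)\ll e^{N_1\|Y\|}\|m\|_M^{N_1},\qquad Y\in\fa_M^-,\ m\in M(\A)^1,\ k\in K .
\end{equation}

\emph{Step 3: the support of $\Theta_\xi$.} We claim that $\Theta_\xi(e^Ymk)\ne0$ implies
\begin{equation}\label{eq:support}
Y=-\sum_{\alpha\in R_\vartheta(P)}t_\alpha\alpha^\vee+O(1)\qquad\text{with }t_\alpha\ge0 .
\end{equation}
Fix $\eta_0\in\CS_P(\xi)$ and write $\theta_0=\theta_{\eta_0}$. For $\eta\in\CS_P(\xi)$, the element $m_\eta=x_\eta x_{\eta_0}^{-1}$ normalizes $M$ and centralizes $T_M$, so it lies in $M(F)$.

Suppose that $\Phi(\eta^{-1}pk)\ne0$, where $p=um'$ with $u\in U(\A)$, $m'\in M(\A)$ and $H_M(m')=Y$. Then $\eta^{-1}pk=hy$ with $h\in H(\A)$ and $y\in\operatorname{supp}f_0$. Hence $(pk)^{-1}x_\eta\theta(pk)=y^{-1}\theta(y)$. It follows that $p^{-1}m_\eta\theta_0(p)$ lies in a compact set that does not depend on $\eta$. We have
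\[
p^{-1}m_\eta\theta_0(p)=u_1\cdot m'^{-1}m_\eta\theta_0(m')\cdot u_2,\qquad u_1\in U(\A),\ u_2\in\theta_0(U)(\A).
\]
Applying $H_P$ shows that $-2Y+H_P(u_2)$ is bounded. Now apply \eqref{eq:orth} with $P'=\theta_0(P)$ and $g=u_2$. Since $H_{P'}(u_2)=0$ and $R(P)\smallsetminus R(P')=R_\vartheta(P)$, we obtain \eqref{eq:support}.

\emph{Step 4.} By the Iwasawa decomposition and \eqref{eq:growth}, the integral in Step 2 is bounded by a multiple of
\[
\int_{M(F)\bs M(\A)^1}\|m\|_M^{N_1-N}dm\ \int e^{\langle\lambda-\rho_P,Y\rangle+N_1\|Y\|}\,dY .
\]
The second integral is over the $Y\in\fa_M^-$ that satisfy \eqref{eq:support}. For such $Y$ we have
\[
\langle\lambda,Y\rangle=\langle\lambda-\nu,Y\rangle\le-c\sum t_\alpha+O(1),\qquad\|Y\|\ll1+\sum t_\alpha .
\]
Both integrals converge once $N$ and $c$ are large. All the estimates are locally uniform in $\lambda$.
\end{proof}

\subsection{Pseudo-Eisenstein series}

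For $f\in C_c^\infty(\fa_M)$ put $\varphi_f=(f\circ H_P)\varphi$ and $E_f(g,\varphi)=\sum_{P(F)\bs G(F)}\varphi_f(\gamma g)$. Let $\hat f(\lambda)=\int f(Y)e^{-\langle\lambda,Y\rangle}dY$. The next formula is modeled on those of \cite{JLR,LR,LO}.

\begin{prop}\label{prop:pseudo}
Choose $\lambda_\xi\in\CD_P(\xi,c)$ for each type $\xi$, with $c$ large. Then, with the dual measures,
\[
\int_{[H]}E_f(h,\varphi)\chi(h)^{-1}dh=\sum_\xi\int_{\lambda_\xi+i(\fa_M^*)^-}\hat f(\lambda)\,J_P(\xi,\varphi,\lambda)\,d\lambda .
\]
The left side converges absolutely even if $\varphi_f$ is replaced by $|\varphi_f|$.
\end{prop}

\begin{proof}
We argue as in Steps 1 and 2 above, now summing over all double cosets. The integral of $\sum_\gamma|\varphi_f(\gamma h)\chi(h)^{-1}|$ is bounded by the integral of $\Psi\cdot\int_{[U]}\Theta(u\,\cdot\,)du$ over a subset of $M(F)U(\A)\bs G(\A)$ on which $H_P$ is bounded. This is finite. So the left side unfolds to
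\[
\sum_{\eta\in P(F)\bs G(F)/H(F)}\int_{P_\eta(F)\bs H_\eta(\A)}\varphi_f(h\eta)\chi_\eta(h)^{-1}dh .
\]
Suppose that a double coset has no admissible element. Integrating first over the unipotent group of Lemma \ref{lem:orbits}(1) gives a constant term of a cusp form along $N\ne1$, so the term vanishes. For $\eta$ of type $\xi$, we integrate first over $[U_\eta]$ and $A_M^+$. This produces the function
\[
\varphi(h\eta)\int_{\fa_M^+}f(Y+H_P(h\eta))e^{-\langle\nu,Y\rangle}dY=\int_{\lambda_\xi+i(\fa_M^*)^-}\hat f(\lambda)\varphi_\lambda(h\eta)\,d\lambda ,
\]
where the equality is Fourier inversion. We conclude by Theorem \ref{thm:conv} and Fubini's theorem.
\end{proof}

\subsection{Complex walls}

The following identity is \cite[Proposition 10.1.1]{LR} in the Galois case. Its local form is \cite[Proposition 5.1]{MOY}.

\begin{prop}\label{prop:wall}
Let $P,P_1\in\CP(M)$ be adjacent along the wall of a complex root $\alpha\in R_\vartheta(P)$. Then $\CD_P(\xi,c)\subset\CD_{P_1}(\xi,c)$. For $c$ large and $\lambda\in\CD_P(\xi,c)$ we have
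\[
J_P(\xi,\varphi,\lambda)=J_{P_1}(\xi,M_{P_1|P}(\lambda)\varphi,\lambda).
\]
\end{prop}

\begin{proof}
The groups $P$ and $P_1=M\ltimes U_1$ have the same imaginary roots, so $\CS_P(\xi)=\CS_{P_1}(\xi)$. The set $R_\vartheta(P_1)$ is obtained from $R_\vartheta(P)$ by removing the multiples of $\alpha$ and of $-\vartheta\alpha$. This gives the inclusion.

Put $V=U\cap U_1$. Then $U_1=V\bar N$, where the roots of $\bar N$ are the negative multiples of $\alpha$. By hypothesis $\theta_\eta(\bar N)\subset V$ for $\eta\in\CS_P(\xi)$. For $Z\in\bar{\mathfrak n}$ the vector $Z+\theta_\eta Z$ lies in the Lie algebra of $(U_1)_\eta$. So $(U_1)_\eta$ maps onto $V\bs U_1$, with kernel $V_\eta$. Moreover $V_\eta=U_\eta$, because no multiple of $\alpha$ is a root of $U\cap\theta_\eta(U)$. Hence
\[
(M_{P_1|P}(\lambda)\varphi)_\lambda(g)=\int_{U_\eta(\A)\bs(U_1)_\eta(\A)}\varphi_\lambda(ug)\,du .
\]
The identity now follows by integration in stages, which is justified by Theorem \ref{thm:conv} for $P$.
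\end{proof}

\section{Regularized periods}\label{sec:reg}

Fix a finite place $v$ of $F$, with uniformizer $\varpi$ and residue field of order $q$. In this section all functions are assumed to be right invariant under some compact open subgroup of $H(F_v)$.

\subsection{The Bernstein center}

Let $\fz$ be the Bernstein center of $H(F_v)$ \cite{BD}. It acts on functions on $H(\A)$ or on $G(\A)$ through right translation. At each level it acts by finite linear combinations of translations. Let $\chi(z)$ be the scalar by which $z\in\fz$ acts on $\chi$.

\begin{defn}
Let $\psi$ be a measurable function on $[H]$ on which $A_G^\theta$ acts by $\chi$. We call $\psi$ \emph{regularizable} if there is $z\in\fz$ such that $\chi(z)\ne0$ and $(z\psi)\chi^{-1}$ is integrable over $[H]^G$. We then put
\[
\int^*\psi=\chi(z)^{-1}\int_{[H]^G}(z\psi)(h)\chi(h)^{-1}dh .
\]
\end{defn}

If $\psi\chi^{-1}$ is integrable, then $\int(z\psi)\chi^{-1}=\chi(z)\int\psi\chi^{-1}$. Since $\fz$ is commutative, it follows that $\int^*$ does not depend on $z$. It also follows that $\int^*$ is linear and extends the convergent integral. It is $(H(\A),\chi)$-equivariant, because $\fz$ commutes with $H(\A)$.

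For $Q=L\ltimes V\in\CQ$, let $\fz_L$ be the Bernstein center of $L_H(F_v)$. Let $\gamma_Q:\fz\to\fz_L$ be the homomorphism through which $\fz$ acts on unnormalized parabolic induction from $Q_H(F_v)$; see \cite[\S2]{BD}. Let $\chi_Q$ be the character $\chi\,\delta_{Q_H}$ of $L_H(\A)$.

\begin{lem}\label{lem:center}
\begin{enumerate}
\item If $\psi$ is a function on $V_H(\A)\bs H(\A)$, then $(z\psi)(lh)=\bigl(\gamma_Q(z)\psi(\,\cdot\,h)\bigr)(l)$ for $l\in L_H(\A)$ and $h\in H(\A)$.
\item We have $\chi(z)=\chi_Q(\gamma_Q(z))$.
\item Every monic $p\in\fz_L[X]$ divides $\gamma_Q(\tilde p)$ for some monic $\tilde p\in\fz[X]$.
\end{enumerate}
\end{lem}

\begin{proof}
The map $\psi\mapsto(h_v\mapsto\psi(\,\cdot\,h_vh^v))$ is an $H(F_v)$-map into a parabolically induced representation. This gives (1). Part (2) holds because $\chi_v$ is a quotient of the unnormalized induction of $\chi_{Q,v}$.

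For (3), recall that each component of the Bernstein variety is a quotient of a torus orbit by a subquotient of the Weyl group. The number of components for $L_H(F_v)$ lying over a given component for $H(F_v)$ is bounded. So every element of $\fz_L$ satisfies on each component a monic equation over $\fz$ of bounded degree, and hence $\fz_L$ is integral over $\fz$. The class of $X$ in $\fz_L[X]/(p)$ is then integral over $\fz$ as well.
\end{proof}

\subsection{Eisenstein series}

By a \emph{regularizing family} we mean a finite product
\[
z_\lambda=\prod_jp_j\bigl(b_j\,q^{\langle\lambda,Y_j\rangle}\bigr),\qquad\lambda\in\CV,
\]
where each $p_j\in\fz[X]$ is monic, $b_j\in\C^\times$, and $0\ne Y_j\in\fa_M^G$. For such a family, $\chi(z_\lambda)$ is holomorphic and not identically zero on $\CV$.

\begin{prop}\label{prop:reg}
There is a regularizing family $z_\lambda$, depending on $\sigma$ but not on $\varphi$, such that $(z_\lambda E(\varphi,\lambda))\chi^{-1}$ is integrable over $[H]^G$ whenever $E$ is holomorphic at $\lambda\in\CV$. It can be chosen to commute with multiplication by functions of $H_G(h)$. The linear forms
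\[
\Per(\varphi,\lambda)=\int^*E(\varphi,\lambda)
\]
form a meromorphic family on $\CV$.
\end{prop}

\begin{proof}
Let $Q=L\ltimes V\ne G$ be in $\CQ$. Choose a non-trivial $\theta$-fixed cocharacter $Y$ of $T_L^G$, and put $t=Y(\varpi^{-1})\in L_H(F_v)$. The element $t$ is central in $L(\A)$, so it defines an element of $\fz_L$. By Lemma \ref{lem:center}(3) there is a monic $p_Q\in\fz[X]$ such that $X-t$ divides $\gamma_Q(p_Q)$.

The compact group of unitary characters $e^{\langle\mu,H_G\rangle}$ of $H(F_v)$ acts on $\fz$ and $\fz_L$ by twisting, and it fixes $t$. We may average the coefficients of $p_Q$ over this group. They then become distributions supported on the kernel of $H_G$, so they commute with multiplication by functions of $H_G$.

By (E4), left translation by $t$ multiplies $E_{Q,w}$ by a scalar $c_{Q,w}(\lambda)=b\,q^{\langle\lambda,w^{-1}Y\rangle}$. Here $b\ne0$ is a constant and $0\ne w^{-1}Y\in\fa_M^G$. By Lemma \ref{lem:center}(1), the element $p_Q(c_{Q,w}(\lambda))$ kills the restriction of $E_{Q,w}$ to $H(\A)$. Let $z_\lambda$ be the product of these elements over all $(Q,w)$.

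Constant terms commute with right translations. So $(z_\lambda E(\varphi,\lambda))_Q$ vanishes on $H(\A)$ for all $Q\ne G$ in $\CQ$. The proposition now follows from Lemma \ref{lem:decay} and (E2).
\end{proof}

\subsection{A local lemma}

The following argument is of a standard kind; compare \cite{BlD,CC}.

\begin{lem}\label{lem:local}
Let $\sigma_v$ be an irreducible smooth representation of $M(F_v)$. The following holds for $\lambda$ outside a countable union of affine hyperplanes of $\CV$. If an $(H(F_v),\chi_v)$-equivariant linear form on $I_P^G(\sigma_v,\lambda)$ vanishes on the functions supported in $\Omega_P(F_v)$, then it is zero.
\end{lem}

\begin{proof}
The set $P(F_v)\bs G(F_v)/H(F_v)$ is finite \cite[\S6]{HW}. We filter the induced representation by these double cosets \cite{BZ}. A non-zero form as in the statement gives a non-zero equivariant form on the subquotient attached to some $\eta\notin\Omega_P(F_v)$. We choose $\eta$ as in Lemma \ref{lem:orbits}(1).

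By Frobenius reciprocity we obtain a linear form $\ell\ne0$ on $\sigma_v$ that is equivariant under $P_\eta(F_v)$, which acts through its image in $M(F_v)$. The character is $e^{-\langle\lambda,H_M\rangle}$ times a character that does not depend on $\lambda$ and is trivial on unipotent subgroups. By Lemma \ref{lem:orbits}(1), $\ell$ factors through the Jacquet module of $\sigma_v$ with respect to $N$. This is a representation of $M'(F_v)$ of finite length.

By Lemma \ref{lem:open}, there is a cocharacter $\mu$ of $T_M^G$ with $\theta_\eta\mu\ne-\mu$. The element $t=(\mu+\theta_\eta\mu)(\varpi)$ lies in $P_\eta(F_v)$ and is central in $M'$. It has finitely many eigenvalues on the Jacquet module. Hence $q^{\langle\lambda,\mu+\theta_\eta\mu\rangle}$ lies in a finite set that does not depend on $\lambda$.

The Killing form $(\cdot,\cdot)$ is $\theta_\eta$-invariant, so $(\mu,\mu+\theta_\eta\mu)>0$ by the Cauchy--Schwarz inequality. The linear form $(\mu,\cdot)$ belongs to $(\fa_M^G)^*$. Therefore $\lambda\mapsto\langle\lambda,\mu+\theta_\eta\mu\rangle$ is not constant on $\CV$, and the lemma follows.
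\end{proof}

\section{Main results}\label{sec:main}

\subsection{The regularized period of an Eisenstein series}

\begin{thm}\label{thm:reg}
If $P$ is not of split type, then $\Per(\varphi,\lambda)$ vanishes identically on $\CV$. If $P$ is of split type, then $J_P^{\mathrm{op}}(\varphi,\lambda)$ continues meromorphically to $\CV$ and
\[
\int^*E(\varphi,\lambda)=J_P^{\mathrm{op}}(\varphi,\lambda).
\]
\end{thm}

\begin{proof}
Let $\lambda\in\CV$ satisfy $\chi(z_\lambda)\ne0$, with $\langle\Re\lambda,\alpha^\vee\rangle$ large for all $\alpha\in R(P)$. Then both $E(\varphi,\lambda)$ and $J_P^{\mathrm{op}}(\varphi,\lambda)$ converge absolutely.

Suppose first that $\varphi(g)=0$ whenever $g_v\notin\Omega_P(F_v)$. Since $\Omega_P$ is right $H$-invariant, we have
\[
E(h,\varphi,\lambda)=\sum_{\gamma\in P(F)\bs\Omega_P(F)}\varphi_\lambda(\gamma h),\qquad h\in H(\A).
\]
By Lemma \ref{lem:open}, the double cosets in $\Omega_P(F)$ are those of $\CS_P(\xi_P)$, and for these $B_\eta=A_G^\theta P_\eta(F)$. By Theorem \ref{thm:conv} and Fubini's theorem, $E(\varphi,\lambda)\chi^{-1}$ is integrable over $[H]^G$, with integral $J_P^{\mathrm{op}}(\varphi,\lambda)$. So $\Per(\varphi,\lambda)=J_P^{\mathrm{op}}(\varphi,\lambda)$ for such $\varphi$.

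As a representation of $G(F_v)$, the space $\CA_P(\sigma)$ is a direct sum of copies of $I_P^G(\sigma_v,\lambda)$, and this decomposition respects supports at $v$. The linear form $\Per(\cdot,\lambda)-J_P^{\mathrm{op}}(\cdot,\lambda)$ is $(H(F_v),\chi_v)$-equivariant, and it vanishes on the sections supported in $\Omega_P(F_v)$. By Lemma \ref{lem:local} it is zero for a dense set of the $\lambda$ under consideration. By continuity it is zero for all of them. The theorem now follows from Proposition \ref{prop:reg}.
\end{proof}

In particular $\Per(\varphi,\lambda)$ does not depend on the auxiliary place $v$.

\subsection{Meromorphic continuation and functional equations}

\begin{thm}\label{thm:main}
Let $P\in\CP(M)$ and let $\xi=(\vartheta,\nu)$ be a type for $P$. Then $J_P(\xi,\cdot,\lambda)$ continues to a meromorphic family of $(H(\A),\chi)$-equivariant linear forms on $\CV_\xi$. If $P'\in\CP(M)$ has the same imaginary roots as $P$, then
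\begin{equation}\label{eq:FE}
J_{P'}(\xi,M_{P'|P}(\lambda)\varphi,\lambda)=J_P(\xi,\varphi,\lambda),\qquad\lambda\in\CV_\xi .
\end{equation}
\end{thm}

\begin{proof}
If $\alpha$ is not imaginary, then $\langle\lambda,\alpha^\vee\rangle$ is not constant on $\CV_\xi$. So by (E2), the operator $M_{P'|P}(\lambda)$ restricts to a meromorphic family on $\CV_\xi$, and the relations (E3) remain valid there.

\emph{Step 1.} Assume that $P$ and $P'$ lie in a parabolic subgroup $Q=L\ltimes V$ such that $\vartheta$ stabilizes $Q$ and acts by $-1$ on $\fa_M^L$. Then $\fa_M^+\subset\fa_L$.

For $\eta\in\CS_P(\xi)$, the groups $Q$ and $L$ are $\theta_\eta$-stable, so $\eta^{-1}Q\eta$ is $\theta$-stable. By Section \ref{sec:symm} and Lemma \ref{lem:orbits}(2) applied to $Q$, the set $\CS_P(\xi)$ is contained in finitely many classes $L(F)\eta_0H(F)$. Fix one such class that meets $\CS_P(\xi)$. We choose $\eta_0$ in it so that $T_0$ contains a maximal split torus of $L_{\eta_0}$.

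Let $\gamma\in L(F)$. Then $\gamma\eta_0$ has type $\xi$ if and only if $\theta_{\gamma\eta_0}$ inverts $(T_M\cap L_{\mathrm{der}})^\circ$. Indeed, conjugation by $\gamma$ changes neither the action on $\fa_L$ nor the character defining $\nu$, since $A_M^+$ is central in $L$ and $U_{\gamma\eta_0}=\gamma V_{\eta_0}\gamma^{-1}$. So these $\gamma$ index the terms of the open intertwining period $J^{\mathrm{op}}_{P\cap L}$ for the group $L$, the involution $\theta_{\eta_0}$ and the character $\chi_{\eta_0}\delta_{Q_{\eta_0}}$.

Choose a compact subgroup $K_0$ with $H_{\eta_0}(\A)=Q_{\eta_0}(\A)K_0$. For $k\in K_0$ define $\varphi^{k,\lambda}\in\CA_{P\cap L}(\sigma)$ by $(\varphi^{k,\lambda})_{\lambda+\rho_Q}(l)=\varphi_\lambda(lk\eta_0)$. For $\lambda\in\CD_P(\xi,c)$, the Iwasawa decomposition gives
\begin{equation}\label{eq:closed}
\sum_\gamma J_P(\gamma\eta_0,\varphi,\lambda)=\int_{K_0}J^{\mathrm{op}}_{P\cap L}(\varphi^{k,\lambda},\lambda+\rho_Q)\,\chi_{\eta_0}(k)^{-1}dk .
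\end{equation}
The sections $\varphi^{k,\lambda}$ have a common level. They are continuous in $(k,\varphi)$ and holomorphic in $\lambda$. By Theorem \ref{thm:reg} for $L$, the right side of \eqref{eq:closed} continues meromorphically, and its integrand is the regularized period of an Eisenstein series on $L$.

We have $(M_{P'|P}(\lambda)\varphi)^{k,\lambda}=M_{P'\cap L|P\cap L}(\lambda+\rho_Q)\varphi^{k,\lambda}$. So by (E3), this Eisenstein series does not change when $(P,\varphi)$ is replaced by $(P',M_{P'|P}(\lambda)\varphi)$. Summing over the classes of $\eta_0$ proves the theorem for $P$ and $P'$.

\emph{Step 2.} Let $P_1,P_2\in\CP(M)$ have the same imaginary roots as $P$, and suppose they have the same real roots as each other. We claim that if $J_{P_1}(\xi)$ continues meromorphically, then so does $J_{P_2}(\xi)$, and \eqref{eq:FE} holds for this pair.

A minimal gallery from $P_1$ to $P_2$ crosses only complex walls. By (E3) we may therefore assume that $P_1$ and $P_2$ are adjacent along the wall of a complex root $\alpha\in R(P_1)$. Either $\alpha\in R_\vartheta(P_1)$ or $-\alpha\in R_\vartheta(P_2)$. In both cases, Proposition \ref{prop:wall} and (E3) give
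\[
J_{P_2}(\xi,\varphi,\lambda)=J_{P_1}(\xi,M_{P_1|P_2}(\lambda)\varphi,\lambda)
\]
on a non-empty open subset of the connected domain of convergence of the left side. This proves the claim.

\emph{Step 3.} Let $P$ and $P'$ be as in the statement. Choose $Y=Y^++Y^-$ and $Y'=Y'^++Y'^-$ in their open chambers in $\fa_M$. We choose $Y$ so that the only roots vanishing at $Y^+$ are the real ones. Then $Q=Q(Y^+)$ is $\vartheta$-stable, and $\vartheta$ acts by $-1$ on $\fa_M^L$.

For small $\varepsilon>0$, put $P_1=Q(Y^++\varepsilon Y^-)$ and $P_1'=Q(Y^++\varepsilon Y'^-)$. Both groups belong to $\CP(M)$ and are contained in $Q$. The group $P_1$ has the same real and imaginary roots as $P$. The group $P_1'$ has the same real and imaginary roots as $P'$. We apply Step 1 to $(P_1,P_1')$, and Step 2 to $(P_1,P)$ and to $(P_1',P')$. The theorem then follows from (E3).
\end{proof}

\subsection{The Maass--Selberg relations}

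We recall Zydor's truncation. Fix a maximal compact subgroup $K_H$ of $H(\A)$ in good position with respect to $S$. Let $H_0^H:H(\A)\to\fa_S$ be the resulting Harish-Chandra map for the minimal parabolic subgroup chosen in Section \ref{sec:symm}.

For $Q=L\ltimes V\in\CQ$ put $\fb_Q=(\fa_L^G)^\theta\subset\fa_S$. Let $Y_Q(h)$ be the orthogonal projection of $H_0^H(h)$ to $\fb_Q$, and let $T_Q$ be that of a point $T\in\fa_S$. For $l\in L_H(\A)$ and $k\in K_H$, the vector $Y_Q(lk)$ is the component of $H_L(l)$ in $\fa_L^G$. The set $\{Y\in\fb_Q\mid Q(Y)=Q\}$ is an open pointed rational cone in $\fb_Q$. Let $\hat\tau_Q$ be the characteristic function of the interior of its dual cone. Put
\[
\Lambda^T\psi(h)=\sum_{Q\in\CQ}(-1)^{\dim\fb_Q}\sum_{\delta\in Q_H(F)\bs H(F)}\hat\tau_Q(Y_Q(\delta h)-T_Q)\,\psi_Q(\delta h).
\]
We use the following result from \cite[\S3]{Zyd}. The inner sums are finite. If $T$ is sufficiently positive and $\psi$ has uniform moderate growth, then $\Lambda^T\psi$ is rapidly decreasing on $H(F)\bs(H(\A)\cap G(\A)^1)$, with bounds given by continuous seminorms of $\psi$.

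For $\kappa\in\fb_{Q,\C}^*$ put
\[
c_Q(\kappa,T)=\int_{\fb_Q}\hat\tau_Q(Y-T_Q)e^{\langle\kappa,Y\rangle}dY .
\]
This converges for $\Re\kappa$ in an open cone. It equals $e^{\langle\kappa,T_Q\rangle}$ times a rational function of $\kappa$, and we extend it to all $\kappa$ by that formula.

For $w$ as in (E4) and $\lambda\in\CV$, let $\kappa=\kappa_{Q,w}(\lambda)\in\fb_{Q,\C}^*$ be the exponent of $E_{Q,w}\chi_Q^{-1}$ along $\fb_Q$. Explicitly,
\[
\kappa_{Q,w}(\lambda)=(w\lambda+\rho_Q-2\rho_{Q_H}-d\chi)|_{\fb_Q}.
\]
For $k\in K_H$, consider the function
\[
\psi^k(l)=E_{Q,w}(lk)\,e^{-\langle\kappa,H_L(l)\rangle},\qquad l\in L(\A).
\]
It is a cuspidal Eisenstein series on $L$, with parameter $w\lambda+\rho_Q-\kappa$, and $A_L^\theta$ acts on it by $\chi_Q$. Let $\varphi^k_{Q,w}(\lambda)$ be its inducing section, which is the restriction to $L(\A)$ of a translate of $M(w,\lambda)\varphi$. Put
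\[
J_{Q,w}(\varphi,\lambda)=\int_{K_H}J^{\mathrm{op}}_{P_w\cap L}\bigl(\varphi^k_{Q,w}(\lambda),\,w\lambda+\rho_Q-\kappa\bigr)\chi(k)^{-1}dk .
\]
The open intertwining period here is that of $(L,\theta,\chi_Q)$, and $dk$ is normalized by the Iwasawa decomposition. Thus $J_{Q,w}$ is an expression of the form \eqref{eq:closed}. It vanishes unless $P_w\cap L$ is of split type in $L$.

\begin{thm}\label{thm:MS}
For $T$ sufficiently positive, the following identity of meromorphic functions holds on $\CV$:
\[
\int_{[H]^G}\Lambda^TE(h,\varphi,\lambda)\,\chi(h)^{-1}dh=\sum_{Q\in\CQ}\sum_w(-1)^{\dim\fb_Q}\,c_Q(\kappa_{Q,w}(\lambda),T)\,J_{Q,w}(\varphi,\lambda).
\]
\end{thm}

\begin{proof}
We may take $\lambda$ in general position. Fix $(Q,w)$ and put
\[
\Xi(h)=\hat\tau_Q(Y_Q(h)-T_Q)\,E_{Q,w}(h).
\]
This is a function on $V_H(\A)L_H(F)\bs H(\A)$. Since $\int^*$ is linear and extends the integral, it is enough to show that $\sum_\delta\Xi(\delta h)$ is regularizable, with regularized integral $c_Q(\kappa,T)J_{Q,w}(\varphi,\lambda)$. By unfolding, it is enough to find $z\in\fz$ with $\chi(z)\ne0$ such that
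\begin{equation}\label{eq:claim}
\int_{A_G^\theta Q_H(F)\bs H(\A)}(z\Xi)(h)\chi(h)^{-1}dh=\chi(z)\,c_Q(\kappa,T)\,J_{Q,w}(\varphi,\lambda),
\end{equation}
with absolute convergence.

\emph{The cone.} Choose $\theta$-fixed cocharacters $r_1,\dots,r_n$ of $T_L^G$ that span the extreme rays of the cone defining $\hat\tau_Q$. Put $t_i=r_i(\varpi^{-1})$, so that $H_L(t_i)=(\log q)\,r_i$. Let $c_i$ be the eigenvalue of $t_i$ on $E_{Q,w}$, and put $d=\prod_i(t_i-c_i)\in\fz_L$. For a function $f$ on $\fb_Q$, the operator $t_i-c_i$ sends $f(Y_Q)E_{Q,w}$ to $c_i(\Delta_if)(Y_Q)E_{Q,w}$, where
\[
\Delta_if(Y)=f(Y+(\log q)r_i)-f(Y).
\]
We triangulate the cone using only the rays $r_i$. The difference operators along the edges of a simplicial cone turn its characteristic function into that of a parallelepiped, up to sign. So, almost everywhere,
\[
d\,\Xi(\,\cdot\,k)=f_1(Y_Q)\,e^{\langle\kappa,Y_Q\rangle}\psi^k,\qquad f_1=\Bigl(\prod_ic_i\Delta_i\Bigr)\hat\tau_Q(\,\cdot-T_Q),
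\]
and $f_1$ is bounded with compact support. By analytic continuation in the exponent,
\begin{equation}\label{eq:laplace}
\int_{\fb_Q}f_1(Y)e^{\langle\kappa,Y\rangle}dY=c_Q(\kappa,T)\prod_i\bigl(c_iq^{-\langle\kappa,r_i\rangle}-c_i\bigr).
\end{equation}

\emph{The Levi subgroup.} Let $z^L\in\fz_L$ be the element given by Proposition \ref{prop:reg} for the Eisenstein series $\psi^k$ on $L$. It does not depend on $k$, and it commutes with multiplication by functions of $H_L$. Hence $z^Ld\,\Xi(\,\cdot\,k)$ is integrable against $\chi_Q^{-1}$ over $A_G^\theta L_H(F)\bs L_H(\A)$, uniformly in $k$. Its integral is the product of \eqref{eq:laplace} and $\chi_Q(z^L)\int^*\psi^k$.

The element $t_i$ acts on $\psi^k$ by $c_iq^{-\langle\kappa,r_i\rangle}$. If $\int^*\psi^k\ne0$, equivariance forces this scalar to equal $\chi_Q(t_i)$. The product over $i$ in \eqref{eq:laplace} is then $\chi_Q(d)$. So in all cases
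\begin{equation}\label{eq:Levi}
\int_{A_G^\theta L_H(F)\bs L_H(\A)}\bigl(z^Ld\,\Xi(\,\cdot\,k)\bigr)\chi_Q^{-1}=\chi_Q(z^Ld)\,c_Q(\kappa,T)\int^*\psi^k .
\end{equation}

\emph{Conclusion.} Up to sign, $z^Ld$ is a product of monic polynomials over $\fz_L$, each evaluated at a scalar $b\,q^{\langle\lambda,Y\rangle}$ with $b\ne0$ and $0\ne Y\in\fa_M^G$. We apply Lemma \ref{lem:center}(3) to each factor. This gives a regularizing family $z$ with $\gamma_Q(z)=e\,z^Ld$ for some $e\in\fz_L$. For $\lambda$ in general position we have $\chi(z)\ne0$.

By Lemma \ref{lem:center}(1) and the Iwasawa decomposition, the left side of \eqref{eq:claim} converges absolutely. It equals $\chi_Q(e)$ times the integral of \eqref{eq:Levi} against $\chi(k)^{-1}dk$. We have $\chi_Q(e\,z^Ld)=\chi(z)$ by Lemma \ref{lem:center}(2). Finally, Theorem \ref{thm:reg} for $L$ identifies $\int^*\psi^k$ with the open intertwining period in the definition of $J_{Q,w}$. This proves \eqref{eq:claim}.
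\end{proof}

For $\lambda$ in general position, the only term in Theorem \ref{thm:MS} that is constant in $T$ is the one with $Q=G$. Hence $\Per(\varphi,\lambda)$ is the constant term of the truncated period, which is the regularized period in the sense of \cite{Zyd}.

\subsection{Distinction and poles}

For an admissible $\eta$ of type $(\vartheta,\nu)$ put
\[
\ell_\eta(\varphi)=\int_{A_M^+M_\eta(F)\bs M_\eta(\A)}\varphi_\nu(m)\,\delta_{P_\eta}(m)^{-1}\chi_\eta(m)^{-1}dm .
\]
This converges by (E1) and the analogue of \eqref{eq:norms} for $M$. We say that $\sigma$ is \emph{$\eta$-distinguished} if $\ell_\eta\ne0$. In the domain of convergence we have
\begin{equation}\label{eq:inner}
J_P(\eta,\varphi,\lambda)=\int_{P_\eta(\A)\bs H_\eta(\A)}\ell_\eta(I(h\eta,\lambda)\varphi)\,\chi_\eta(h)^{-1}dh .
\end{equation}
We call $\eta$ \emph{isolated} if $P(\A)\eta H(\A)\cap G(F)=P(F)\eta H(F)$. This holds, for instance, if every $M_\eta$-torsor over $F$ that is everywhere locally trivial is trivial.

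\begin{cor}\label{cor:dist}
\begin{enumerate}
\item If $J_P(\xi)\ne0$, then $\sigma$ is $\eta$-distinguished for some $\eta$ of type $\xi$. If some $E_f(\varphi)$ has a non-zero period, then $\sigma$ is $\eta$-distinguished for some admissible $\eta$.
\item Conversely, suppose that $\sigma$ is $\eta$-distinguished for an isolated $\eta$ of type $\xi$. Then $J_P(\xi,\cdot,\lambda)\ne0$ for every $\lambda$ in the domain of convergence, and some $E_f(\varphi)$ has a non-zero period. If moreover $\xi=\xi_P$, then the regularized period of $E(\varphi,\lambda)$ is not identically zero.
\end{enumerate}
\end{cor}

\begin{proof}
Part (1) follows from \eqref{eq:inner} and Proposition \ref{prop:pseudo}.

For (2), choose $\varphi$ with $\ell_\eta(I(\eta,\lambda)\varphi)\ne0$. If $\beta$ is a smooth function on the compact space $P(\A)\bs G(\A)$, then $\beta\varphi\in\CA_P(\sigma)$. By Theorem \ref{thm:conv}, the map $\beta\mapsto J_P(\xi,\beta\varphi,\lambda)$ is integration against a finite complex measure. This measure is a sum over $\eta'\in\CS_P(\xi)$ of measures carried by the Borel sets $P(\A)\bs P(\A)\eta'H(\A)$.

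Since $\eta$ is isolated, its set is disjoint from all the others. The measure on it is the image of the density in \eqref{eq:inner} under a continuous injection. That density is continuous and does not vanish at $h=1$. So the total measure is non-zero, and $J_P(\xi,\beta\varphi,\lambda)\ne0$ for some $\beta$.

The same argument applies to the absolutely convergent unfolding of $\int_{[H]}E_f(\beta\varphi)\chi^{-1}$ in the proof of Proposition \ref{prop:pseudo}. Here we choose $f$ with $\int_{\fa_M^+}f(Y+H_P(\eta))e^{-\langle\nu,Y\rangle}dY\ne0$. The last assertion follows from Theorem \ref{thm:reg}.
\end{proof}

For the last result, let $P$ be maximal, with opposite $\bar P$. If $\xi=(\vartheta,\nu)$ is a type and $\vartheta$ is trivial on $\fa_M^G$, then $\CV_\xi$ is a hyperplane in $\CV$. In this case $J_P(\xi,\varphi,\lambda)$ converges on all of $\CV_\xi$, because $R_\vartheta(P)$ is empty.

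\begin{cor}\label{cor:pole}
Let $P$ be maximal. Let $\xi$ be a type for $P$ that is not a type for $\bar P$, with $\vartheta$ trivial on $\fa_M^G$. Let $\lambda_0\in\CV_\xi$ and suppose that $J_P(\xi,\varphi,\lambda_0)\ne0$. Then at least one of $E(\varphi,\lambda)$ and $J_P^{\mathrm{op}}(\varphi,\lambda)$ fails to be holomorphic at $\lambda_0$. In particular, $E(\varphi,\lambda)$ has a pole at $\lambda_0$ if $P$ is not of split type, or if $\sigma$ is not $\eta$-distinguished for any $\eta$ of type $\xi_P$.
\end{cor}

\begin{proof}
Suppose that both are holomorphic at $\lambda_0$. Then the left side of the identity in Theorem \ref{thm:MS} is holomorphic there, and so is the term with $Q=G$. The section $M_{\bar P|P}(\lambda)\varphi$ is also holomorphic there, since $(M_{\bar P|P}(\lambda)\varphi)_\lambda$ differs from the constant term $E(\varphi,\lambda)_{\bar P}$ by an entire function.

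For each remaining pair $(Q,w)$ we have $L=wMw^{-1}$, and $w^{-1}Qw$ is $P$ or $\bar P$. By Section \ref{sec:symm}, the map $(Q,w)\mapsto\eta=w^{-1}$ is a bijection from these pairs onto the admissible double cosets, for $P$ or for $\bar P$, whose involution is $\vartheta$. The function $J_{Q,w}$ is a convergent period of cusp forms, so it is holomorphic at $\lambda_0$.

Let $Y$ be the unit vector of $\fb_Q$ with $Q(Y)=Q$. Then $-c_Q(\kappa,T)=e^{\langle\kappa,T_Q\rangle}/\langle\kappa,Y\rangle$. The exponent $\kappa_{Q,w}$ vanishes at $\lambda_0$ exactly when $\eta$ has type $\xi$. By hypothesis this happens only when $w^{-1}Qw=P$. In that case $\langle\kappa,Y\rangle=\langle\lambda-\nu,Y_P\rangle$, where $Y_P\in\fa_M^G$ is the unit vector with $Q(Y_P)=P$. Moreover $J_{Q,w}(\varphi,\lambda_0)=J_P(\eta,\varphi,\lambda_0)$.

So the right side of the identity has a simple pole along $\CV_\xi$, whose residue at $\lambda_0$ is $J_P(\xi,\varphi,\lambda_0)\ne0$. This is a contradiction. The last assertion follows from Corollary \ref{cor:dist}(1).
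\end{proof}

\end{document}
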